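\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Uniqueness of decreasing galactic models]{Uniqueness, global minimality and stability of decreasing steady states of the gravitational Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q83; 35A02; 35B35; 85A05}
\keywords{Vlasov--Poisson system; Uniqueness of critical points; Convexity along paths; Rearrangements; Orbital stability.}

\begin{abstract}
We prove that a spherical steady state of the gravitational Vlasov--Poisson system which is a nonincreasing function of the particle energy is determined by its distribution function. Up to translations, it is the only global minimizer of the Hamiltonian among its rearrangements and their weak limits. As a consequence it is orbitally stable under arbitrary perturbations. We assume only that the state lies in $L^{9/7}$ and has finite kinetic energy, so cusps, jumps and infinite extent are allowed. The Hamiltonian is concave on straight lines, but it is strictly convex along paths which move each level set so that the reciprocal radius of every mass shell is an affine function of the parameter. The same paths apply to anisotropic models and to the relativistic system.
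\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The gravitational Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_t f+v\cdot\nabla_x f+\nabla\psi_f\cdot\nabla_v f=0,\qquad
\rho_f=\int_{\R^3}f\,dv,\qquad \psi_f=|x|^{-1}*\rho_f,
\end{equation}
describes the phase space density $f\ge0$ of the stars of a galaxy \cite{BT}. It has a very large family of equilibria. Its flow preserves the measure of each superlevel set of $f$, as well as the Hamiltonian
\[
H(f)=K(f)-\tfrac12D(\rho_f),\qquad K(f)=\frac12\int_{\R^6}|v|^2f,\qquad
D(\rho)=\iint\frac{\rho(x)\rho(x')}{|x-x'|}\,dx\,dx' .
\]
A natural candidate for a stable equilibrium is therefore the state of lowest energy among all rearrangements of a given density \cite{WZS,Aly}. Such a state is a nonincreasing function of the particle energy. The converse is more delicate. Is every equilibrium of this form a state of lowest energy? Can two different ones be rearrangements of each other? Since $H$ is concave, the usual convexity argument is not available.

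\smallbreak
In this paper we answer both questions. We work in the cone
\[
\cE=\{f\ge0;\ \|f\|<\infty\},\qquad \|f\|:=\|f\|_{L^{9/7}(\R^6)}+\big\||v|^2f\big\|_{L^1(\R^6)},
\]
on which $H$ is finite and continuous, see \eqref{interp}. We write $f^\#$ for the decreasing rearrangement of $f$, a function on $(0,\infty)$. A \emph{profile} is a nonnegative, nonincreasing, right continuous function $h\in L^{9/7}(0,\infty)$, and we set
\[
\cC(h)=\Big\{f\in\cE;\ \int_{\R^6}(f-\tau)_+\le\int_0^\infty(h-\tau)_+\ \text{ for all }\tau>0\Big\}.
\]
This convex set contains all $f\in\cE$ with $f^\#=h$, and all their weak limits in $\cE$. A \emph{decreasing model} is a function $Q\in\cE\setminus\{0\}$ such that $\rho_Q$ is radial and
\[
Q(x,v)=F\big(\tfrac12|v|^2-\psi_Q(x)\big)\quad\text{a.e., for some nonincreasing }F:\R\to[0,\infty].
\]
It is constant along the characteristics of \eqref{VP}, and hence a steady state. Our main result reads as follows.

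\begin{theorem}\label{th:main}
Let $h\neq0$ be a profile. Then
\begin{enumerate}[i)]
\item there is exactly one decreasing model $Q$ with $Q^\#=h$;
\item $H(f)\ge H(Q)$ for all $f\in\cC(h)$, with equality if and only if $f=Q(\cdot-x_0,\cdot)$ for some $x_0\in\R^3$.
\end{enumerate}
\end{theorem}

The minimum is also stable.

\begin{theorem}\label{th:compact}
Let $Q$ be a decreasing model. If $f_n\in\cE$ satisfy $f_n^\#\to Q^\#$ in $L^{9/7}$ and $\limsup H(f_n)\le H(Q)$, then $\inf_{x_0}\|f_n(\cdot+x_0,\cdot)-Q\|\to0$.
\end{theorem}

Call a curve $t\mapsto f(t)\in\cE$ \emph{conservative} if $f(t)^\#=f(0)^\#$ and $H(f(t))\le H(f(0))$ for all $t\geq0$. Classical solutions of \eqref{VP} with data in $C^1_c$, which are global \cite{Pf,LP}, are conservative. Theorem \ref{th:compact} gives the following by contradiction.

\begin{corollary}\label{cor:stab}
Every decreasing model $Q$ is orbitally stable: for each $\varepsilon>0$ there is $\delta>0$ such that every conservative curve with
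\[
\|f(0)^\#-Q^\#\|_{L^{9/7}}<\delta,\qquad H(f(0))<H(Q)+\delta
\]
satisfies $\inf_{x_0}\|f(t,\cdot+x_0,\cdot)-Q\|<\varepsilon$ for all $t\ge0$. Both conditions hold if $\|f(0)-Q\|$ is small enough.
\end{corollary}

Let us compare with earlier work. The linear stability of decreasing models goes back to Antonov \cite{An} and Doremus, Feix and Baumann \cite{DFB}. Nonlinear stability was first proved for minimizers of problems involving finitely many conserved quantities, among them the polytropes and the Plummer sphere; see \cite{GR1,LMR08}. Such minimizers need not be unique \cite{Sch}, and they do not exhaust the decreasing models. The King model was treated under symmetric perturbations in \cite{GR2,GL}.

The closest result to ours is that of Lemou, M\'ehats and Rapha\"el \cite{LMR12}, made quantitative in \cite{Le}. They consider a continuous, compactly supported model for which $F$ is $C^1$ with $F'<0$ below the cut-off energy. They prove that it is a strict \emph{local} minimizer of $H$ among its rearrangements, modulo translations, and deduce orbital stability. To our knowledge, global minimality and uniqueness had remained open, even in this class. The same is true of the stability of general models with a cusp or with infinite extent, such as those of Hernquist and Jaffe (Example \ref{ex}). On the other hand, our stability statements come with no rate.

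\smallbreak
We follow the principle of Bonheure, F\"oldes, Moreira dos Santos, Salda\~na and Tavares \cite{BFMST}: if a functional is strictly convex along a path, and the path leaves a critical point slowly enough, then the functional increases strictly along the path. The criterion below adapts it to gravitational energies. For $\omega:\R^3\to[0,\infty)$ we put $K_\omega(f)=\int\omega(v)f$ and $H_\omega(f)=K_\omega(f)-\frac12D(\rho_f)$.

\begin{theorem}\label{th:path}
Let $(f_t)_{t\in[0,1]}$ be nonnegative functions on $\R^6$ with $K_\omega(f_t)<\infty$ and with radial densities $\rho_{f_t}\in L^{6/5}(\R^3)$. Assume that
\begin{enumerate}[a)]
\item there are a $\sigma$-finite measure space $(\Xi,\mu)$ and measurable $y_0,y_1:\Xi\to(0,\infty)$ such that, with $y_t=(1-t)y_0+ty_1$,
\[
\int_{|x|<1/\eta}\rho_{f_t}\,dx=\mu\{y_t>\eta\}\qquad\text{for all }\eta>0,\ t\in[0,1];
\]
\item $t\mapsto K_\omega(f_t)$ is strictly convex;
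\item $\int(\omega(v)-\psi_{f_0}(x))(f_t-f_0)\ge0$ for all $t\in[0,1]$.
\end{enumerate}
Then $t\mapsto H_\omega(f_t)$ is strictly convex and $H_\omega(f_1)>H_\omega(f_0)$.
\end{theorem}

Condition c) expresses that $f_0$ is a critical point. The Lipschitz condition of \cite{BFMST} is replaced by the estimate $D(\rho_{f_t}-\rho_{f_0})=o(t)$, which follows from a) without any comparison between the endpoints. This is why we need neither regularity nor decay of $Q$.

\smallbreak
To see how b) arises, take the indicator function of a set $\{|v|<p(|x|)\}$ of volume $\sigma$. Let $1/y(m)$ be the radius of the ball that contains mass $m$. Then, for some constant $\kappa>0$,
\[
H=\kappa\int_0^\sigma y^{8/3}|y'|^{-2/3}\,dm-\int_0^\sigma m\,y\,dm .
\]
The last term is concave in the radius $1/y$, but it is linear in $y$, and the first term is strictly convex in $y$. A general model is a superposition of such indicator functions, and we move all of them at once. They may fail to be nested on the way. This is harmless, because their superposition stays in $\cC(h)$.

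Our path is a variant of McCann's displacement interpolation \cite{Mc}, which for radial densities is affine in the radius. The one-layer functional above describes a polytropic gas, for which uniqueness is classical, see \cite{LY}. Other interpolation arguments for such one-component models appear in \cite{CCH,DYY}. The rearrangement with respect to the particle energy in Section \ref{sec:prelim}, and the fact that it lowers $H$, are taken from \cite{Aly,WZS,LMR11,LMR12}.

\smallbreak
Section \ref{sec:path} proves Theorem \ref{th:path}, and Section \ref{sec:prelim} gathers tools on rearrangements. Theorems \ref{th:main} and \ref{th:compact} are proved in Section \ref{sec:iso}. Section \ref{sec:aniso} treats models that also depend on the angular momentum, and Section \ref{sec:rel} the relativistic system.

\section{Proof of Theorem \ref{th:path}}\label{sec:path}

Recall that $D$ is a continuous, positive definite quadratic form on $L^{6/5}(\R^3)$. Expanding it, we find
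\begin{equation}\label{expand}
H_\omega(g)-H_\omega(f)=\int_{\R^6}(\omega-\psi_f)(g-f)-\tfrac12D(\rho_g-\rho_f).
\end{equation}
If $\rho\in L^{6/5}$ is radial, of any sign, Newton's theorem allows us to replace $|x-x'|^{-1}$ in $D(\rho)$ by $\min\{|x|^{-1},|x'|^{-1}\}$. Therefore
\begin{equation}\label{newton}
D(\rho)=\int_0^\infty N(\eta)^2\,d\eta,\qquad N(\eta):=\int_{|x|<1/\eta}\rho\,dx .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:path}]
\emph{Step 1. Convexity.} Put $N_t(\eta)=\mu\{y_t>\eta\}$. By a), \eqref{newton} and Tonelli's theorem,
\[
D(\rho_{f_t})=\iint_{\Xi\times\Xi}\min\{y_t(\xi),y_t(\xi')\}\,d\mu(\xi)\,d\mu(\xi').
\]
The integrand is concave in $t$. By b), the function $j(t)=H_\omega(f_t)$ is strictly convex.

\smallbreak
\noindent\emph{Step 2. We claim that $D(\rho_{f_t}-\rho_{f_0})=o(t)$ as $t\to0$.} Let $I_t(\xi)$ be the closed interval with endpoints $y_0(\xi)$ and $y_t(\xi)$. Then $|N_t(\eta)-N_0(\eta)|\le\mu\{\xi;\ \eta\in I_t(\xi)\}$, and \eqref{newton} gives
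\begin{equation}\label{overlap}
\frac1t D(\rho_{f_t}-\rho_{f_0})\le\iint_{\Xi\times\Xi}\frac{|I_t(\xi)\cap I_t(\xi')|}{t}\,d\mu(\xi)\,d\mu(\xi').
\end{equation}
With $z=\max\{y_0,y_1\}$ we have $|I_t|\le tz$. The integrand is thus at most $\min\{z(\xi),z(\xi')\}$, whose integral is
\[
\int_0^\infty\mu\{z>\eta\}^2\,d\eta\le\int_0^\infty(N_0+N_1)^2\,d\eta\le2D(\rho_{f_0})+2D(\rho_{f_1})<\infty .
\]
If $y_0(\xi)\ne y_0(\xi')$, the integrand in \eqref{overlap} vanishes for small $t$. This is the case for almost every pair $(\xi,\xi')$: by a), $N_0$ is finite and continuous, so all level sets of $y_0$ are $\mu$-null. The claim follows by dominated convergence.

\smallbreak
\noindent\emph{Step 3. Conclusion.} By \eqref{expand}, c) and Step 2, $\liminf_{t\to0}(j(t)-j(0))/t\ge0$. This quotient is strictly increasing in $t$ by Step 1, so it is positive at $t=1$.
\end{proof}

\section{Preliminary results}\label{sec:prelim}

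Splitting the integral in $v$ at $|v|=R$ and optimizing in $R$ gives $|\rho_f|\le C\|f(x,\cdot)\|_{L^{9/7}}^{3/4}\||v|^2f(x,\cdot)\|_{L^1}^{1/4}$. The inequalities of H\"older and Hardy--Littlewood--Sobolev then yield, for $f$ of any sign,
\begin{equation}\label{interp}
\|\psi_f\|_{L^6}+D(\rho_f)^{1/2}\le C\|\rho_f\|_{L^{6/5}}\le C\|f\|_{L^{9/7}}^{3/4}\,\big\||v|^2f\big\|_{L^1}^{1/4}.
\end{equation}
In particular $H\ge K-CK^{1/2}$ on subsets of $\cE$ that are bounded in $L^{9/7}$.

We recall that, for $f\ge0$, the inequalities which define $\cC(h)$ are equivalent to
\begin{equation}\label{sets}
\int_Sf\le\int_0^{|S|}h\qquad\text{for all sets $S$ of finite measure}.
\end{equation}
Integrating them against $\tau^{-5/7}d\tau$ shows that they imply $\|f\|_{L^{9/7}}\le\|h\|_{L^{9/7}}$.

We denote by $\rho^*$ the symmetric decreasing rearrangement of a function $\rho\ge0$ on $\R^3$, and we use two known results for nonnegative $\rho,\rho_n\in L^{6/5}(\R^3)$.
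\begin{itemize}
\item[(R1)] \cite[Theorems 3.7 and 3.9]{LL} $D(\rho)\le D(\rho^*)$, and equality holds only if $\rho$ is a translate of $\rho^*$.
\item[(R2)] \cite[Theorem 1]{BG} If $\rho_n^*\to\rho$ in $L^{6/5}$ and $D(\rho_n)\to D(\rho)$, then there are $x_n\in\R^3$ with $D(\rho_n(\cdot+x_n)-\rho)\to0$.
\end{itemize}

\smallbreak
Call $\psi$ \emph{admissible} if $\psi\in L^6(\R^3)$ and $\psi\ge c(1+|x|)^{-1}$ for some $c>0$. Note that $\psi_f$ is admissible for $f\in\cE\setminus\{0\}$. For admissible $\psi$ and $e<0$ set
\[
E_\psi(x,v)=\tfrac12|v|^2-\psi(x),\qquad a_\psi(e)=|\{E_\psi<e\}|=c_0\int_{\R^3}(\psi+e)_+^{3/2}\,dx,
\]
where $c_0=8\sqrt2\pi/3$. The function $a_\psi$ is finite and continuous, and it is strictly increasing where it is positive. It tends to $0$ as $e\to-\infty$ and to $\infty$ as $e\to0$. Thus for each $\sigma>0$ there is a unique $e_\psi(\sigma)<0$ such that
\[
\Omega_\psi(\sigma):=\{E_\psi<e_\psi(\sigma)\}
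\]
has volume $\sigma$; we put $\Omega_\psi(0)=\emptyset$. In other words, $a_\psi\circ E_\psi$ carries Lebesgue measure on $\{E_\psi<0\}$ to Lebesgue measure on $(0,\infty)$. Given a profile $h$, we write $\sigma(\tau)=|\{h>\tau\}|$ and define
\begin{equation}\label{hpsi}
h_\psi:=\int_0^\infty\mathbf 1_{\Omega_\psi(\sigma(\tau))}\,d\tau=
\begin{cases}h(a_\psi(E_\psi))&\text{a.e. on }\{E_\psi<0\},\\0&\text{elsewhere.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:bath}
Let $h$ be a profile and let $\psi$ be admissible. Then
\begin{enumerate}[i)]
\item $h_\psi\in\cE$ and $(h_\psi)^\#=h$;
\item $\int E_\psi(f-h_\psi)\ge0$ for $f\in\cC(h)$, with equality only if $f=h_\psi$;
\item $\int E_\psi(f-h_\psi)\ge-C\|\psi\|_{L^6}^{4/3}\|f^\#-h\|_{L^{9/7}}$ for $f\in\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{i)} The second assertion is clear from \eqref{hpsi}. On $\{E_\psi<0\}$ both $\frac12|v|^2$ and $|E_\psi|$ are at most $\psi$, and
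\begin{equation}\label{holder}
\int_{\{E_\psi<0\}}\psi^{9/2}\,dx\,dv=c_0\int_{\R^3}\psi^6\,dx .
\end{equation}
Hence $K(h_\psi)<\infty$ by H\"older's inequality.

\emph{ii)} We have
\[
\int E_\psi(f-h_\psi)=\int(E_\psi)_+f+\int_{-\infty}^0\Big(\int_0^{a_\psi(e)}h-\int_{\{E_\psi<e\}}f\Big)de,
\]
which is nonnegative by \eqref{sets}. If it vanishes, then by continuity $\int_{\Omega_\psi(\sigma)}f=\int_0^\sigma h$ for every $\sigma$. For each $\tau>0$ we obtain
\[
\int(f-\tau)_+\ge\int_{\Omega_\psi(\sigma(\tau))}(f-\tau)=\int_0^\infty(h-\tau)_+\ge\int(f-\tau)_+ .
\]
So $f\ge\tau$ a.e. in $\Omega_\psi(\sigma(\tau))$ and $f\le\tau$ a.e. outside this set. Letting $\tau$ range over the positive rationals, we get $f=h_\psi$.

\emph{iii)} Apply ii) to the profile $k=f^\#$. Then use \eqref{holder}, H\"older's inequality and the identity $\|k_\psi-h_\psi\|_{L^{9/7}}=\|k-h\|_{L^{9/7}}$.
\end{proof}

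The next lemma reduces our problems to radial potentials.

\begin{lemma}\label{lem:sym}
Let $h$ be a profile and $f\in\cE\setminus\{0\}$. Put $\psi=\psi_f$, $g=h_\psi$ and $\tilde g=h_{\psi^*}$. Then $\rho_{\tilde g}=\rho_g^*$ and
\begin{equation}\label{chain}
H(f)-H(\tilde g)=\int E_\psi(f-g)+\tfrac12D(\rho_f-\rho_g)+\tfrac12\big[D(\rho_g^*)-D(\rho_g)\big].
\end{equation}
The last two terms are nonnegative, and so is the first if $f\in\cC(h)$.
\end{lemma}

\begin{proof}
The function $\psi^*$ is admissible and $a_{\psi^*}=a_\psi$. Hence $g=G(E_\psi)$ and $\tilde g=G(E_{\psi^*})$ with the same nonincreasing function $G$. Integrating in $v$, we find $\rho_g=\Gamma(\psi)$ and $\rho_{\tilde g}=\Gamma(\psi^*)$ with $\Gamma$ nondecreasing, so $\rho_{\tilde g}=\rho_g^*$. In the same way $K(g)=K(\tilde g)$. Now \eqref{chain} follows from \eqref{expand}, and the signs follow from (R1) and Lemma \ref{lem:bath}.
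\end{proof}

We say that $f$ is \emph{spherically symmetric} if $f(Ax,Av)=f(x,v)$ for all $A\in O(3)$.

\begin{lemma}\label{lem:comp}
Let $f_n\in\cE$ satisfy $f_n^\#\to h$ in $L^{9/7}$ and $\sup H(f_n)<\infty$. Along a subsequence, the following holds for some $f\in\cC(h)$.
\begin{enumerate}[i)]
\item $f_n\rightharpoonup f$ in $L^{9/7}$, $\rho_{f_n}\rightharpoonup\rho_f$ in $L^{6/5}$, and $K(f)\le\liminf K(f_n)$.
\item If all $f_n$ are spherically symmetric, then $D(\rho_{f_n}-\rho_f)\to0$.
\item If $D(\rho_{f_n}-\rho_f)\to0$, then $H(f)\le\liminf H(f_n)$. If in addition $f^\#=h$ and $\limsup H(f_n)\le H(f)$, then $\|f_n-f\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{i)} By \eqref{interp}, $K(f_n)$ and $\|\rho_{f_n}\|_{L^{6/5}}$ are bounded. Let $f$ be a weak limit in $L^{9/7}$. The convex functionals $K$ and $\int(\,\cdot-\tau)_+$ are weakly lower semicontinuous, which gives the inequality for $K$ and $f\in\cC(h)$. Since $\int_{|v|>R}f_n\le2K(f_n)/R^2$, the densities converge in the sense of distributions, and hence weakly in $L^{6/5}$.

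\emph{ii)} Let $T_\delta(s)=\min\{(s-\delta)_+,1/\delta\}$. As $\{f_n^\#\}$ is relatively compact, $\|f_n-T_\delta(f_n)\|_{L^{9/7}}\to0$ as $\delta\to0$, uniformly in $n$. By \eqref{interp}, the densities of these differences are uniformly small in the norm $D^{1/2}$.

For fixed $\delta$, the functions $T_\delta(f_n)$ are bounded in $L^1\cap L^\infty$ and have bounded kinetic energy. Their densities are radial, and they are bounded in $L^1\cap L^{5/3}$ by the same splitting that led to \eqref{interp}. The associated functions $N$ in \eqref{newton} are therefore monotone and bounded by $C\min\{1,\eta^{-6/5}\}$. By Helly's theorem and dominated convergence, they form a relatively compact subset of $L^2(0,\infty)$.

Consequently $\{\rho_{f_n}\}$ is totally bounded for the norm $D^{1/2}$. Along a Cauchy subsequence, $D(\rho_{f_n}-\rho_f)\le\liminf_kD(\rho_{f_n}-\rho_{f_k})\to0$.

\emph{iii)} The first assertion follows from i). Under the additional hypotheses we have $\|f_n\|_{L^{9/7}}\to\|f\|_{L^{9/7}}$, so $f_n\to f$ strongly in $L^{9/7}$. We also have $K(f_n)\to K(f)$, and Scheff\'e's lemma gives $|v|^2f_n\to|v|^2f$ in $L^1$.
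\end{proof}

\section{Isotropic models}\label{sec:iso}

\subsection{Uniqueness and global minimality}
We first identify the decreasing models as the radial critical points of $H$ on $\cC(h)$.

\begin{lemma}\label{lem:crit}
Let $Q\in\cE\setminus\{0\}$ have radial density, and let $h=Q^\#$. Then $Q$ is a decreasing model if and only if $Q=h_{\psi_Q}$.
\end{lemma}

\begin{proof}
Put $\psi=\psi_Q$ and let $Q=F(E_\psi)$. The set $\{E_\psi<0\}$ has infinite measure and $Q\in L^{9/7}$, so $F=0$ on $[0,\infty)$. Thus $Q=k_\psi$ for the nonincreasing function $k=F\circ e_\psi$, and $k=Q^\#$ a.e. The converse is clear from \eqref{hpsi}.
\end{proof}

The following proposition contains the construction of the path.

\begin{proposition}\label{prop:path}
Let $Q$ be a decreasing model and $h=Q^\#$. Let $\psi$ be admissible, radial and nonincreasing. If $h_\psi\ne Q$, then $H(h_\psi)>H(Q)$.
\end{proposition}

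\begin{proof}
Put $\psi_0=\psi_Q$, which is radial and nonincreasing by Newton's theorem, and $\psi_1=\psi$.

\smallbreak
\noindent\emph{Step 1. Mass coordinates.} Let $i\in\{0,1\}$ and let $\tau>0$ be such that $\sigma(\tau)>0$. Then
\[
\Omega_{\psi_i}(\sigma(\tau))=\big\{\tfrac{4\pi}3|v|^3<\rho_{i,\tau}(|x|)\big\},\qquad
\rho_{i,\tau}=c_0\big(\psi_i+e_{\psi_i}(\sigma(\tau))\big)_+^{3/2}.
\]
The function $\rho_{i,\tau}$ is nonincreasing. It is positive and finite on a bounded interval $(0,R)$, and zero for $r>R$. Hence $r\mapsto\int_{B_r}\rho_{i,\tau}$ is a locally bi-Lipschitz bijection of $(0,R)$ onto $(0,\sigma(\tau))$. Let $1/y_i(\tau,\cdot)$ be its inverse. We set
\[
\Xi=\{(\tau,m);\ \tau>0,\ 0<m<\sigma(\tau)\},\qquad d\mu=d\tau\,dm,\qquad y_t=(1-t)y_0+ty_1 .
\]
Each $y_t(\tau,\cdot)$ is decreasing and locally bi-Lipschitz, and $q_t:=-\partial_my_t$ is positive a.e. and affine in $t$.

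\smallbreak
\noindent\emph{Step 2. The path.} Let $\rho_{t,\tau}$ be the radial density that gives mass $|\{m;\ y_t(\tau,m)>1/r\}|$ to $B_r$. Its total mass is $\sigma(\tau)$. From $dm=4\pi r^2\rho_{t,\tau}\,dr$ and $r=1/y_t$ we obtain
\begin{equation}\label{density}
\rho_{t,\tau}(1/y_t)=\frac{y_t^4}{4\pi q_t}\qquad\text{for a.e. }m .
\end{equation}
These functions are jointly measurable in $(\tau,r)$, since the enclosed masses are. Define
\[
\Omega_{t,\tau}=\big\{\tfrac{4\pi}3|v|^3<\rho_{t,\tau}(|x|)\big\},\qquad f_t=\int_0^\infty\mathbf 1_{\Omega_{t,\tau}}\,d\tau,
\]
with $\Omega_{t,\tau}=\emptyset$ if $\sigma(\tau)=0$. By \eqref{hpsi} and Lemma \ref{lem:crit}, $f_0=Q$ and $f_1=h_\psi$. The density of $f_t$ is $\int\rho_{t,\tau}\,d\tau$, so condition a) of Theorem \ref{th:path} holds.

\smallbreak
\noindent\emph{Step 3. Kinetic energy.} The mean of $\frac12|v|^2$ over a centered ball of volume $\rho$ is $\frac3{10}(3\rho/4\pi)^{2/3}$. Therefore \eqref{density} gives
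\begin{equation}\label{kin}
K(f_t)=\kappa\int_\Xi y_t^{8/3}q_t^{-2/3}\,d\mu,\qquad \kappa=\frac3{10}\Big(\frac3{16\pi^2}\Big)^{2/3}.
\end{equation}
The Hessian of $(y,q)\mapsto y^{8/3}q^{-2/3}$ has positive diagonal entries and determinant $\frac{16}9y^{10/3}q^{-10/3}$. So this function is strictly convex on $(0,\infty)^2$. Since $K(f_0)$ and $K(f_1)$ are finite, so is $K(f_t)$. Since $f_0\ne f_1$, the functions $y_0$ and $y_1$ differ on a set of positive measure, and condition b) holds.

\smallbreak
\noindent\emph{Step 4. Criticality.} We have $|\Omega_{t,\tau}|=\sigma(\tau)$. For every set $S$ of finite measure,
\[
\int_Sf_t\le\int_0^\infty\min\{|S|,\sigma(\tau)\}\,d\tau=\int_0^{|S|}h .
\]
By \eqref{sets} and Step 3, $f_t\in\cC(h)$, and so $\rho_{f_t}\in L^{6/5}$. Condition c) is now Lemma \ref{lem:bath} ii) for the potential $\psi_Q$. Theorem \ref{th:path} gives $H(f_1)>H(f_0)$.
\end{proof}

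\begin{proof}[Proof of Theorem \ref{th:main}]
Let $d=\inf_{\cC(h)}H$, which is finite by \eqref{interp}. The set $\cC(h)$ contains some $f\ne0$, by Lemma \ref{lem:bath} i). Its rearrangement $f(\lambda x,v/\lambda)$ has energy $\lambda^2K(f)-\frac\lambda2D(\rho_f)$, which is negative for small $\lambda$. Thus $d<0=H(0)$.

\smallbreak
\noindent\emph{Step 1. Uniqueness.} Suppose that $Q\ne Q'$ are decreasing models with profile $h$. By Lemma \ref{lem:crit} and Proposition \ref{prop:path}, $H(Q')>H(Q)$. Exchanging their roles gives a contradiction.

\smallbreak
\noindent\emph{Step 2. Existence.} By Lemma \ref{lem:sym} there is a minimizing sequence of spherically symmetric functions with profile $h$. Lemma \ref{lem:comp} yields a minimizer $Q\ne0$ with radial density. For $f=Q$ the left side of \eqref{chain} is nonpositive, so all terms on the right vanish. By Lemma \ref{lem:bath} ii), $Q=h_{\psi_Q}$. Hence $Q$ is a decreasing model with $Q^\#=h$ and $H(Q)=d$. By Step 1, it is the only decreasing model with this profile.

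\smallbreak
\noindent\emph{Step 3. The case of equality.} Let $f\in\cC(h)$ be any minimizer, and use the notation of Lemma \ref{lem:sym}. Again all terms in \eqref{chain} vanish. So $f=g$, $D(\rho_f)=D(\rho_f^*)$ and $H(\tilde g)=H(Q)$. Proposition \ref{prop:path} gives $\tilde g=Q$, whence $\rho_f^*=\rho_Q$. By (R1), $\rho_f=\rho_Q(\cdot-x_0)$ for some $x_0$. Finally, $f=h_{\psi_f}=Q(\cdot-x_0,\cdot)$.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{th:compact}]
It suffices to prove the assertion along a subsequence. Let $h=Q^\#$. By \eqref{interp}, $\psi_n=\psi_{f_n}$ is bounded in $L^6$, and $f_n\ne0$ for large $n$. Put $g_n=h_{\psi_n}$ and $\tilde g_n=h_{\psi_n^*}$.

\smallbreak
\noindent\emph{Step 1. The symmetrized sequence converges.} We have $H(\tilde g_n)\ge H(Q)$ by Theorem \ref{th:main}. By Lemma \ref{lem:bath} iii), the first term on the right of \eqref{chain} is bounded below by $-o(1)$. It follows that
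\begin{equation}\label{gaps}
H(\tilde g_n)\to H(Q),\qquad D(\rho_{f_n}-\rho_{g_n})\to0,\qquad D(\rho_{g_n}^*)-D(\rho_{g_n})\to0 .
\end{equation}
By Lemma \ref{lem:comp}, a subsequence of $\tilde g_n$ converges weakly to a minimizer with radial density. This minimizer is a translate of $Q$. A nonzero function in $L^{6/5}$ cannot be radial about two different points, so it is $Q$ itself. Lemma \ref{lem:comp} iii) gives $\|\tilde g_n-Q\|\to0$, and then $\rho_{g_n}^*=\rho_{\tilde g_n}\to\rho_Q$ in $L^{6/5}$ by \eqref{interp}.

\smallbreak
\noindent\emph{Step 2. Conclusion.} By \eqref{gaps} and (R2), there are $x_n$ such that the densities of $\hat f_n=f_n(\cdot+x_n,\cdot)$ converge to $\rho_Q$ in the norm $D^{1/2}$. Let $f\in\cC(h)$ be the weak limit of $\hat f_n$ given by Lemma \ref{lem:comp}. Then $\rho_f=\rho_Q$ and $H(f)\le H(Q)$. Theorem \ref{th:main} gives $f=Q$, and Lemma \ref{lem:comp} iii) gives $\|\hat f_n-Q\|\to0$.
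\end{proof}

\begin{remark}
If moreover $Q\in L^1$ and $\int f_n\to\int Q$, Scheff\'e's lemma shows that $\hat f_n\to Q$ in $L^1$. This gives stability in the norm $\|(1+|v|^2)f\|_{L^1}$ used in \cite{LMR12}.
\end{remark}

\begin{example}[The models of Hernquist and Jaffe]\label{ex}
In suitable units, the potentials and densities of \cite{He} and \cite{Ja} are, respectively,
\[
\psi=\frac1{1+r},\quad\rho=\frac{\psi^4}{2\pi(1-\psi)}\qquad\text{and}\qquad
\psi=\log\Big(1+\frac1r\Big),\quad\rho=\frac4\pi\sinh^4\frac\psi2 .
\]
In both cases $\rho=\sum_{k\ge4}\gamma_k\psi^k$ with $\gamma_k\ge0$. Hence $\rho$ is the density of $Q=F(E_\psi)$, where
\[
F(e)=(2\pi)^{-3/2}\sum_{k\ge4}\gamma_k\frac{\Gamma(k+1)}{\Gamma(k-\frac12)}(-e)_+^{k-3/2}
\]
is nonincreasing. In the first case $F(-s)\le Cs^{5/2}(1-s)^{-5/2}$ and $a_\psi(-s)\le Cs^{-3/2}(1-s)^{9/2}$ for $0<s<1$. In the second, $F(-s)\le Cs^{5/2}e^{2s}$ and $a_\psi(-s)\le Cs^{-3/2}e^{-3s}$ for $s>0$. These bounds give $Q\in L^{9/7}$, and $K(Q)\le\int\psi\rho<\infty$. So both models are global minimizers in their classes and are orbitally stable, although they are unbounded and have unbounded support.
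\end{example}

\section{Anisotropic models}\label{sec:aniso}

A spherically symmetric function depends only on
\[
r=|x|,\qquad w=x\cdot v/r,\qquad \ell=|x\times v|^2,
\]
and $dx\,dv=4\pi^2\,dr\,dw\,d\ell$. Let $f^\natural(\cdot,\ell)$ be the decreasing rearrangement of $f(\cdot,\cdot,\ell)$, viewed as a function on $\Pi=(0,\infty)\times\R$. Spherically symmetric classical solutions of \eqref{VP} preserve $f^\natural$. We consider spherically symmetric steady states
\begin{equation}\label{aniso}
Q=F(E_{\psi_Q},\ell)\in\cE\setminus\{0\},\qquad F(\cdot,\ell)\text{ nonincreasing for every }\ell .
\end{equation}
Let $\cC_{\rm sph}(Q)$ be the set of spherically symmetric $f\in\cE$ such that $\int_\Pi(f-\tau)_+\le\int_\Pi(Q-\tau)_+$ for a.e. $\ell$ and all $\tau>0$. Local minimality and stability in the symmetric class were proved in \cite{LMR11} for regular, compactly supported models. Here is the global statement.

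\begin{theorem}\label{th:aniso}
Let $Q$ satisfy \eqref{aniso}.
\begin{enumerate}[i)]
\item $Q$ is the only minimizer of $H$ on $\cC_{\rm sph}(Q)$. In particular, it is the only steady state of the form \eqref{aniso} with the rearrangement $Q^\natural$.
\item If $f_n\in\cE$ are spherically symmetric, $f_n^\natural\to Q^\natural$ in $L^{9/7}$ and $\limsup H(f_n)\le H(Q)$, then $\|f_n-Q\|\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1. Rearrangement for fixed $\ell$.} Let $f\in\cE\setminus\{0\}$ be spherically symmetric, and put $\psi=\psi_f$ and $y=1/r$. By Newton's theorem, $\psi=\int\min\{y,|x'|^{-1}\}\rho_f(x')\,dx'$. This is a concave function of $y$, it tends to $0$ as $y\to0$, and it is at least $c\min\{y,1\}$. Hence, for $\ell>0$,
\[
E_\psi=\tfrac12w^2+U,\qquad U=\tfrac12\ell y^2-\psi,
\]
where $U$ is convex in $y$, tends to $0$ as $y\to0$, and tends to $\infty$ as $y\to\infty$. For $e<0$ the slice of $\{E_\psi<e\}$ at $\ell$ is
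\begin{equation}\label{slice}
\{(r,w)\in\Pi;\ 2|w|<n(r)\},\qquad n=2\sqrt{2(e-U)_+}.
\end{equation}
Here $n$ is continuous, and $\{n>0\}$ is empty or an interval with compact closure in $(0,\infty)$. The area of \eqref{slice} is continuous in $e$ and strictly increasing where positive. It increases from $0$ to $\infty$, because $-U\ge c'/r$ for large $r$.

We can therefore define $h_\psi$ by \eqref{hpsi} in each slice, with $h=Q^\natural(\cdot,\ell)$. It has the same $L^{9/7}$ norm as $Q$, so $h_\psi\in\cE$ by \eqref{holder}. The proofs of Lemma \ref{lem:bath} ii) and Lemma \ref{lem:crit} apply in almost every slice. Thus $Q=h_{\psi_Q}$, and $h_\psi$ is the only minimizer of $g\mapsto\int E_\psi g$ on $\cC_{\rm sph}(Q)$. If $f\in\cC_{\rm sph}(Q)$, then \eqref{expand} shows that $H(f)\ge H(h_{\psi_f})$, with equality only if $f=h_{\psi_f}$.

\smallbreak
\noindent\emph{Step 2. The path.} Suppose that $f_1=h_{\psi_f}$ differs from $f_0=Q$. Let $\sigma(\tau,\ell)$ be the area of $\{Q(\cdot,\cdot,\ell)>\tau\}$. The corresponding superlevel set of $f_i$ has the form \eqref{slice}, with a function $n_i$. For $0<m<\sigma(\tau,\ell)$ define $y_i(\tau,\ell,m)$ by $\int_0^{1/y_i}n_i\,dr=m$. It is $C^1$ in $m$ with negative derivative.

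Put $d\mu=4\pi^2d\tau\,d\ell\,dm$, $y_t=(1-t)y_0+ty_1$ and $q_t=-\partial_my_t$. Let $n_t$ be the density of the image of $dm$ under $1/y_t$, so that $n_t(1/y_t)=y_t^2/q_t$. Finally, set
\[
f_t=\int_0^\infty\mathbf 1_{\{2|w|<n_t\}}\,d\tau .
\]
Condition a) of Theorem \ref{th:path} holds by construction. Since $|v|^2=w^2+\ell y^2$,
\[
K(f_t)=\int\Big[\frac1{24}\Big(\frac{y_t^2}{q_t}\Big)^2+\frac\ell2\,y_t^2\Big]d\mu .
\]
The first term is the square of a nonnegative convex function of $(y_t,q_t)$, and the second is strictly convex in $y_t$. This gives b). Step 4 of the proof of Proposition \ref{prop:path}, applied in each slice, shows that $f_t\in\cC_{\rm sph}(Q)$, and c) follows from Step 1. Hence $H(f_1)>H(Q)$.

We conclude that $H(f)>H(Q)$ for all $f\in\cC_{\rm sph}(Q)\setminus\{0,Q\}$. The function $Q(\lambda x,v/\lambda)$ belongs to $\cC_{\rm sph}(Q)$ and has negative energy for small $\lambda$, so also $H(0)>H(Q)$. This proves i).

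\smallbreak
\noindent\emph{Step 3. Proof of ii).} Rearrangement is a contraction in $L^{9/7}$, so $f_n^\#\to Q^\#$. Along any subsequence, Lemma \ref{lem:comp} provides a spherically symmetric weak limit $f$ with $H(f)\le H(Q)$. For every $\tau>0$ and every Borel set $B$, weak lower semicontinuity gives
\[
\int_{\{\ell\in B\}}(f-\tau)_+\le\liminf\int_{\{\ell\in B\}}(f_n-\tau)_+=\int_{\{\ell\in B\}}(Q-\tau)_+ .
\]
So $f\in\cC_{\rm sph}(Q)$, and $f=Q$ by i). Lemma \ref{lem:comp} iii) completes the proof.
\end{proof}

As in Corollary \ref{cor:stab}, every model \eqref{aniso} is thus stable under spherically symmetric perturbations.

\section{The relativistic Vlasov--Poisson system}\label{sec:rel}

We now take $\omega(v)=\sqrt{1+|v|^2}-1$ and
\[
\cE_\omega=\{f\in L^1\cap L^\infty(\R^6);\ f\ge0,\ K_\omega(f)<\infty\}.
\]
Here the kinetic and potential energies scale in the same way under concentration, and $H_\omega$ can be unbounded below on a class of rearrangements. The variational results of \cite{HR,LMR09} accordingly impose a smallness condition. The next theorem needs none: the mere existence of a decreasing steady state forces $H_\omega$ to be bounded below on its class.

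\begin{theorem}\label{th:rel}
Let $Q\in\cE_\omega\setminus\{0\}$ have radial density and satisfy $Q=F(\omega(v)-\psi_Q(x))$ with $F$ nonincreasing. If $f\in\cE_\omega$ and $\int(f-\tau)_+\le\int(Q-\tau)_+$ for all $\tau>0$, then $H_\omega(f)\ge H_\omega(Q)$. Equality holds only if $f$ is a translate of $Q$ in $x$.
\end{theorem}

\begin{proof}
\emph{Step 1. Rearrangements.} For $f\in\cE_\omega$ we have $\rho_f\le C\|f\|_{L^\infty}^{1/4}(\int|v|f\,dv)^{3/4}$, so $\rho_f\in L^1\cap L^{4/3}\subset L^{6/5}$. Replace $E_\psi$ by $\omega(v)-\psi(x)$, and $c_0s_+^{3/2}$ by
\[
|\{\omega<s\}|=\tfrac{4\pi}3(s_+^2+2s_+)^{3/2}.
\]
For admissible $\psi$, the function $a_\psi$ keeps all the properties listed before \eqref{hpsi}. With $h=Q^\#$ we have $h_\psi\in\cE_\omega$, because
\[
K_\omega(h_\psi)\le\int\psi\,h_\psi\le\|h\|_{L^1}+C\|h\|_{L^\infty}\int_{\{\psi>1\}}\psi^4\,dx<\infty .
\]
Lemma \ref{lem:bath} ii), Lemma \ref{lem:sym} and Lemma \ref{lem:crit} then hold with the same proofs.

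\smallbreak
\noindent\emph{Step 2. The path.} In the proof of Proposition \ref{prop:path} only \eqref{kin} changes. It becomes
\[
K_\omega(f_t)=\int_\Xi W\big(c\,\Lambda(y_t,q_t)\big)\,d\mu,\qquad\Lambda(y,q)=q\,(y/q)^{4/3},\qquad c=\Big(\frac3{16\pi^2}\Big)^{1/3},
\]
where $W(p)$ is the mean of $\omega(pu)$ over $|u|<1$. The function $\Lambda$ is convex, and $W$ is strictly increasing and strictly convex on $(0,\infty)$. So $W(c\Lambda)$ is convex. If it were affine on a segment, $\Lambda$ would be constant there, contradicting the strict convexity of $\Lambda^2$. Hence Proposition \ref{prop:path} holds for $H_\omega$.

\smallbreak
\noindent\emph{Step 3. Conclusion.} For $f\ne0$, Lemma \ref{lem:sym} and Proposition \ref{prop:path} give $H_\omega(f)\ge H_\omega(\tilde g)\ge H_\omega(Q)$. The case of equality is treated as in Step 3 of the proof of Theorem \ref{th:main}. To handle $f=0$, take $\psi=(1+|x|)^{-1}$. Since $\omega\le\frac12|v|^2$, the function $h_\psi(\lambda x,v/\lambda)$ has negative energy for small $\lambda$. Therefore $H_\omega(Q)<0=H_\omega(0)$.
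\end{proof}

\begin{thebibliography}{99}

\bibitem{Aly} J.-J. Aly, On the lowest energy state of a collisionless self-gravitating system under phase space volume constraints, \emph{Mon. Not. R. Astron. Soc.} 241 (1989), 15--27.

\bibitem{An} V. A. Antonov, Remarks on the problem of stability in stellar dynamics, \emph{Soviet Astron.} 4 (1961), 859--867.

\bibitem{BT} J. Binney and S. Tremaine, \emph{Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.

\bibitem{BFMST} D. Bonheure, J. F\"oldes, E. Moreira dos Santos, A. Salda\~na and H. Tavares, Paths to uniqueness of critical points and applications to partial differential equations, \emph{Trans. Amer. Math. Soc.} 370 (2018), 7081--7127.

\bibitem{BG} A. Burchard and Y. Guo, Compactness via symmetrization, \emph{J. Funct. Anal.} 214 (2004), 40--73.

\bibitem{CCH} V. Calvez, J. A. Carrillo and F. Hoffmann, Uniqueness of stationary states for singular Keller--Segel type models, \emph{Nonlinear Anal.} 205 (2021), 112222.

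\bibitem{DYY} M. G. Delgadino, X. Yan and Y. Yao, Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations, \emph{Comm. Pure Appl. Math.} 75 (2022), 3--59.

\bibitem{DFB} J.-P. Doremus, M. R. Feix and G. Baumann, Stability of encounterless spherical stellar systems, \emph{Phys. Rev. Lett.} 26 (1971), 725--728.

\bibitem{GL} Y. Guo and Z. Lin, Unstable and stable galaxy models, \emph{Comm. Math. Phys.} 279 (2008), 789--813.

\bibitem{GR1} Y. Guo and G. Rein, Isotropic steady states in galactic dynamics, \emph{Comm. Math. Phys.} 219 (2001), 607--629.

\bibitem{GR2} Y. Guo and G. Rein, A non-variational approach to nonlinear stability in stellar dynamics applied to the King model, \emph{Comm. Math. Phys.} 271 (2007), 489--509.

\bibitem{HR} M. Had\v zi\'c and G. Rein, Global existence and nonlinear stability for the relativistic Vlasov--Poisson system in the gravitational case, \emph{Indiana Univ. Math. J.} 56 (2007), 2453--2488.

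\bibitem{He} L. Hernquist, An analytical model for spherical galaxies and bulges, \emph{Astrophys. J.} 356 (1990), 359--364.

\bibitem{Ja} W. Jaffe, A simple model for the distribution of light in spherical galaxies, \emph{Mon. Not. R. Astron. Soc.} 202 (1983), 995--999.

\bibitem{Le} M. Lemou, Extended rearrangement inequalities and applications to some quantitative stability results, \emph{Comm. Math. Phys.} 348 (2016), 695--727.

\bibitem{LMR08} M. Lemou, F. M\'ehats and P. Rapha\"el, The orbital stability of the ground states and the singularity formation for the gravitational Vlasov Poisson system, \emph{Arch. Ration. Mech. Anal.} 189 (2008), 425--468.

\bibitem{LMR09} M. Lemou, F. M\'ehats and P. Rapha\"el, Stable ground states for the relativistic gravitational Vlasov--Poisson system, \emph{Comm. Partial Differential Equations} 34 (2009), 703--721.

\bibitem{LMR11} M. Lemou, F. M\'ehats and P. Rapha\"el, A new variational approach to the stability of gravitational systems, \emph{Comm. Math. Phys.} 302 (2011), 161--224.

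\bibitem{LMR12} M. Lemou, F. M\'ehats and P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012), 145--194.

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{LY} E. H. Lieb and H.-T. Yau, The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics, \emph{Comm. Math. Phys.} 112 (1987), 147--174.

\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991), 415--430.

\bibitem{Mc} R. J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997), 153--179.

\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992), 281--303.

\bibitem{Sch} J. Schaeffer, Steady states in galactic dynamics, \emph{Arch. Ration. Mech. Anal.} 172 (2004), 1--19.

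\bibitem{WZS} H. Wiechen, H. J. Ziegler and K. Schindler, Relaxation of collisionless self-gravitating matter: the lowest energy state, \emph{Mon. Not. R. Astron. Soc.} 232 (1988), 623--646.

\end{thebibliography}

\end{document}
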